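# Envy-Free and Proportional Cake Cutting with Connected Pieces: Bounded, but Not Polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** Segal-Halevi, Hassidim and Aumann asked whether a finite protocol can give each of $n$ agents a single interval of cake, with no envy and with value at least $1/n$ for everyone, if some cake may be discarded. This was open for every $n\ge4$. We give a deterministic protocol that uses $O(n^{n+4}\log n)$ Robertson–Webb queries. We also prove that $2^{\Omega(n^{1/3})}$ queries are necessary, even with randomization. If the guarantee is lowered to $1/(2n-1)$, then $O(n^6\log n)$ queries suffice. Both protocols rest on Aziz's certified trimming.

## 1. Introduction

A cake can always be divided without envy into $n$ intervals [Str80, Woo80, Su99], but for $n\ge3$ no finite query protocol finds such a division [Str08]. Segal-Halevi, Hassidim and Aumann [SHA16] observed that this impossibility depends on allocating the whole cake. They allowed cake to be discarded and required that every agent still get a specified fraction of her value for the whole cake. The best possible fraction is the proportional share $1/n$. They achieved it for three agents and left open whether any finite protocol achieves it for more.

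The best previous guarantees for exactly envy-free connected pieces, and ours, are as follows.

| Source | Agents | Value guaranteed | Queries |
|---|---|---|---|
| [SHA16] | 3 | $1/3$ | 54 |
| [SHA16] | 4 | $1/7$ | 65 |
| [SHA16] | $n$ | $1/2^{n-1}$ | $O(n2^n)$ |
| Aziz and Mackenzie [AM16] | $n$ | $1/(3n)$ | $n^{2n+3}$ |
| **Theorem 1** | $n$ | $1/n$ | $O(n^{n+4}\log n)$ |
| **Theorem 2** | $n$ | $1/(2n-1)$ | $O(n^6\log n)$ |

The advances of 2026 concern other problems. The single-exponential and polynomial protocols [YB26, MS26a, Azi26] produce disconnected bundles. The new results on connected pieces [FHLT26, KRS26, MS26b] concern complete allocations.

**Theorem 1.** A deterministic protocol gives each of $n$ agents one interval, worth at least $1/n$ to her, with no envy, using $O(n^{n+4}\log n)$ queries.

**Theorem 2.** A deterministic protocol gives each of $n$ agents one interval, worth at least $1/(2n-1)$ to her, with no envy, using $O(n^6\log n)$ queries.

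**Theorem 3.** Every randomized protocol that meets the guarantee of Theorem 1 with probability at least $2/3$ needs $2^{\Omega(n^{1/3})}$ queries. This holds even for strictly positive, piecewise constant value densities.

Theorems 1 and 2 hold for all nonatomic valuations and all valid answers to cut queries. Theorems 1 and 3 show that the problem of [SHA16] has query complexity $2^{n^{\Theta(1)}}$. To our knowledge, no superpolynomial lower bound for it was known.

**Ideas and credit.** The key idea of Aziz's protocol [Azi26] is *certified trimming*. Among all envy-free ways to shorten given pieces from the left, one is best for all agents at once, and a median algorithm finds it with polynomially many queries. Aziz applies it repeatedly to accumulate disconnected bundles. We use it to reduce the connected problem to choosing the right endpoints of the pieces. A fixed-point argument, in which agents choose among *menus* of intervals, then shows that these endpoints can be taken from a list known in advance.

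Theorem 2 trims once per agent. Trimming also underlies the $1/(3n)$ guarantee of [AM16], and counting gaps between held intervals is familiar from approximate envy-freeness [ABKR19].

Theorem 3 reduces from the communication complexity of Brouwer fixed points [GKP19]. Fixed points have been encoded in envy constraints before, for complete allocations [HR23, KRS26, MS26b]. Our use of staggered copies follows the sampling technique of [CDT09], and representing a point by one number is inspired by Kolmogorov's superposition theorem.

## 2. Preliminaries

The cake is $[0,1]$. Agent $i$ has a nonatomic probability measure $v_i$, with $F_i(x)=v_i([0,x])$. An *evaluation query* returns $F_i(x)$. A *cut query* returns some $x$ with a prescribed value of $F_i(x)$. Up to a factor of two, these are the Robertson–Webb queries.

An *allocation* gives each agent a closed interval, with disjoint interiors. It is *envy-free* if no agent values another's interval above her own. It is *proportional* if every agent gets at least $1/n$ of her total value. An agent is *hungry* if she values every interval of positive length positively.

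### Certified trimming

Consider $m$ agents and $m$ *pieces*, which are intervals of positive length with disjoint interiors. A *suffix* of $[a,b]$ is an interval $[x,b]\subseteq[a,b]$. A *suffix allocation* gives each agent a suffix of a different piece. A piece is *whole* if its suffix is the entire piece, and *trimmed* otherwise. An agent's *favorites* are the pieces whose suffixes she values most.

**Theorem A** ([Azi26, Lemmas 6 and 7, Proposition 1]). For hungry agents, a deterministic procedure Trim returns an envy-free suffix allocation with the following properties.

* **(T1)** Every nonempty set $J$ of trimmed pieces contains a favorite of more than $|J|$ agents. In particular, some piece is whole.
* **(T2)** Each suffix is at least as long as the suffix of the same piece in any other envy-free suffix allocation. Hence every agent's value is at least as large.

Trim uses $O(m^5\log m)$ queries. Its number of arithmetic operations and comparisons is bounded in terms of $m$.

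### Reduction to hungry agents

The next lemma adapts the tie-breaking simulation of [Azi26, Appendix B]. It lets us assume hungry agents in Sections 3 and 4.

**Lemma 1.** Suppose a deterministic protocol returns, for hungry agents, an envy-free allocation with all values at least $\theta$. Suppose it uses at most $Q$ queries and a number of arithmetic operations and comparisons bounded in terms of $n$. Then $Q+O(n^2)$ queries achieve the same guarantee for arbitrary agents.

*Proof.* Make the protocol finish by evaluating every output endpoint for every agent. Run it over the ordered field $\mathbb R(\eta)$, where $\eta$ is a positive infinitesimal. Write $\operatorname{st}$ for the limit as $\eta\to0$.

We maintain a finite set $X$ of virtual points and a nondecreasing map $\phi:X\to[0,1]$ to real points. For each agent $i$ we keep a table of pairs $(p,a)$ with $p\in X$. The table is strictly increasing in both coordinates and satisfies $\operatorname{st}a=F_i(\phi(p))$. Initially $X=\{0,1\}$, $\phi$ is the identity, and each table is $\{(0,0),(1,1)\}$.

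A query not answered by the table falls strictly between consecutive entries $(p^-,a^-)$ and $(p^+,a^+)$.

* *Evaluation at $p$.* If $p\notin X$, insert it with the image of its predecessor in $X$. Ask for $b=F_i(\phi(p))$, which lies in $[\operatorname{st}a^-,\operatorname{st}a^+]$. Answer with some $a\in(a^-,a^+)$ satisfying $\operatorname{st}a=b$. One of $b$, $a^-+\eta(a^+-a^-)$ and $a^+-\eta(a^+-a^-)$ works.
* *Cut at $a$.* Ask for $x$ with $F_i(x)=\operatorname{st}a$. Move $x$ to the nearest point of $[\phi(p^-),\phi(p^+)]$, which does not change $F_i(x)$. Choose consecutive points of $X\cap[p^-,p^+]$ whose images bracket $x$. Answer with their midpoint $p$, and insert it with $\phi(p)=x$.

In both cases add $(p,a)$ to the table. The invariants are preserved.

Any finite part of this run depends on finitely many signs of rational functions. For all small real $\eta>0$, it is therefore a true run on the hungry profile obtained by interpolating the tables linearly. So the run stops within the assumed bounds, and its output satisfies the required weak inequalities for all small $\eta$. Letting $\eta\to0$ shows that the image of the output under $\phi$ satisfies them for the real agents. ∎

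## 3. A bounded protocol

Ask every agent $i$ for her *marks* $0=e_{i0}<e_{i1}<\dots<e_{in}=1$, defined by $F_i(e_{ij})=j/n$. A *marked partition* has cuts $0=c_0<c_1<\dots<c_n=1$ with $c_j\in\{e_{1j},\dots,e_{nj}\}$ for every $j$. There are at most $n^{n-1}$ marked partitions.

> **Protocol.** Run Trim on every marked partition. Return an outcome in which every agent has value at least $1/n$.

To prove that such an outcome exists, we use the classical existence theorem. We need the form in which preferences may depend on all the cuts.

**Theorem B** ([Str80, Woo80, Su99]). Let $\Sigma=\{t:0=t_0\le t_1\le\dots\le t_n=1\}$, and let $u_{ij}:\Sigma\to\mathbb R$ be continuous for $i,j\in[n]$. Suppose that an index $j$ with $t_{j-1}=t_j$ never maximizes $u_{ij}(t)$ for any $i$. Then there are $t\in\Sigma$ and a permutation $\pi$ with $u_{i\pi(i)}(t)=\max_ju_{ij}(t)$ for every $i$.

**Lemma 2.** Some marked partition has a proportional, envy-free suffix allocation.

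Rounding right endpoints down to marks is discontinuous, so Theorem B does not apply directly. We instead offer a menu containing all the rounded intervals, and let each one enter the menu gradually.

*Proof.* Choose a continuous nondecreasing surjection $\phi:[0,1]\to[0,1]$ such that $\phi^{-1}(e)$ is an interval of positive length for every mark $e\in(0,1)$. Let $w_e$ be the continuous function that is $0$ to the left of this interval, $1$ to its right, and linear on it. Thus $w_e(z)>0$ implies $\phi(z)\ge e$, and $\phi(z)>e$ implies $w_e(z)=1$.

For $t\in\Sigma$ and $j<n$, *menu $j$* consists of the intervals
$$\Big[\,e-w_e(t_j)\max\{e-\phi(t_{j-1}),0\},\ \ e\,\Big],\qquad e\in\{e_{1j},\dots,e_{nj}\}.$$
Menu $n$ consists of the single interval $[\phi(t_{n-1}),1]$. Every interval of positive length in menu $j$ lies in $[\phi(t_{j-1}),\phi(t_j)]$.

Let $u_{ij}(t)$ be agent $i$'s largest value for an interval in menu $j$. This function is continuous, and it is zero when $t_{j-1}=t_j$.

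We claim that $\max_ju_{ij}(t)\ge1/n$ for all $i$ and $t$. Let $j<n$ be the least index with $\phi(t_j)>e_{ij}$, and let $j=n$ if there is none. Then $\phi(t_{j-1})\le e_{i,j-1}$, and menu $j$ contains $[\phi(t_{j-1}),e_{ij}]$. This interval contains $[e_{i,j-1},e_{ij}]$, which proves the claim.

Theorem B now gives $t$ and $\pi$. Give agent $i$ her best interval $I_j$ in menu $j=\pi(i)$. Then $v_i(I_j)\ge1/n$, and for every $k$,
$$v_i(I_j)=u_{ij}(t)\ge u_{ik}(t)\ge v_i(I_k).$$

Let $c_j$ be the right endpoint of $I_j$. The intervals $I_1,\dots,I_n$ have positive length and disjoint interiors, and they appear in this order. Hence the $c_j$ form a marked partition, and $I_j$ is a suffix of $[c_{j-1},c_j]$. ∎

*Proof of Theorem 1.* By (T2), Trim returns a proportional envy-free allocation on the partition of Lemma 2. The protocol uses $n^{n-1}\cdot O(n^5\log n)$ queries. Lemma 1 removes the assumption that agents are hungry. ∎

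## 4. Half the proportional share with polynomially many queries

*Proof of Theorem 2.* Put $\theta=1/(2n-1)$. We serve the agents one at a time and maintain the following invariant.

> The $k$ served agents hold intervals with disjoint interiors. Each values her own interval at least $\theta$ and envies no other. Every waiting agent values every held interval at most $\theta$.

This holds for $k=0$, and for $k=n$ it is the theorem. Suppose it holds for some $k<n$. Call the currently held intervals *old*.

*Form regions.* Cut the cake at the right endpoints of the old intervals, obtaining at most $k+1$ segments. From the right end of each segment, repeatedly cut off the shortest interval that some waiting agent values at $\theta$. Call these intervals *full regions*. Stop when every waiting agent values the remainder of the segment below $\theta$. If the remainder has positive length, it is also a region.

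Every waiting agent values every region at most $\theta$. By the invariant and hungriness, each old interval is a suffix of the rightmost region of its segment.

Let $f$ be the number of full regions. Any waiting agent's valuation gives $1<(f+k+1)\theta$, so
$$f\ge 2n-1-k\ge k+1 .$$
Also $f\le n/\theta$, so forming the regions takes $O(n^3)$ queries.

*Trim.* Keep the $k$ regions containing old intervals, together with any $k+1$ full regions. This gives $m$ distinct regions, where $k+1\le m\le2k+1$. Add $m-k$ dummy agents, who value each kept region at $1$, spread uniformly. Run Trim on these regions with the served agents and the dummies. Some region stays whole, so a dummy's favorites are exactly the whole regions.

*No served agent loses value.* Let $J$ be the set of regions that contain an old interval and whose new suffix is strictly shorter than that interval. These regions are trimmed, so no dummy has a favorite in $J$.

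Suppose a served agent has a favorite in $J$. Her new value is then below her value for some old interval, and hence below her old value. By envy-freeness, the region containing her own old interval must also belong to $J$. Thus at most $|J|$ agents have a favorite in $J$, and (T1) forces $J=\varnothing$. Every old interval is therefore contained in a new suffix. By envy-freeness, every served agent still has value at least $\theta$.

*Serve one more agent.* At least $k+1$ kept regions are full, so a dummy holds one of them, and holds it whole. Give this region to a waiting agent who values it at $\theta$, and discard the other dummies' suffixes. No served agent envies this region. Every agent who was waiting values every allocated suffix at most $\theta$. So the invariant holds for $k+1$.

There are $n$ rounds of $O(n^5\log n)$ queries each. Lemma 1 completes the proof. ∎

## 5. The lower bound

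We build a cake on which every proportional envy-free allocation reveals an approximate fixed point in dimension $d=\Theta(n^{1/3})$.

The positions of $d$ groups of pieces, called *trains*, determine a point $h\in[0,1]^d$. Chains of envy constraints, called *wires*, encode $h$ in the length of one piece and look up a coordinate of the displacement at $h$. They force the lengths of two other pieces, called *gauges*, to differ by a fixed multiple of that coordinate. Proportionality forces all gauges to be nearly equal, so the displacement is small.

### 5.1 The hard problem

All vector norms are maximum norms.

**Theorem C** (Ganor, Karthik and Pálvölgyi [GKP19, Corollary 1.3]). There are constants $L_0,\varepsilon_0>0$ with the following property. Let $d$ be even. Alice knows the first $d/2$ coordinates of an $L_0$-Lipschitz map $f:[0,1]^d\to[0,1]^d$, and Bob knows the others. Finding $x$ with $\|f(x)-x\|\le\varepsilon_0$ requires $2^{\Omega(d)}$ bits of randomized communication.

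For $h\in[0,1]^d$, let $c(h)$ be obtained by clamping each coordinate $2h_t-\frac12$ to $[0,1]$. Define
$$g_t(h)=h_t-\tfrac14-\tfrac12f_t(c(h)).$$
Each $g_t$ is known to one player, is $(L_0+1)$-Lipschitz, and satisfies $|g_t|\le1$. Moreover,
$$h_t=1\Rightarrow g_t(h)\ge\tfrac14,\qquad h_t=0\Rightarrow g_t(h)\le-\tfrac14. \tag{1}$$
Since clamping is 1-Lipschitz, $\|f(c(h))-c(h)\|\le2\|g(h)\|$.

Fix constant integers $q\ge\max\{100,48/\varepsilon_0\}$ and $m\ge(L_0+1)q$, and put $\tau=1/q$. Finding $h$ with $\|g(h)\|\le24\tau$ then requires $2^{\Omega(d)}$ bits.

Call $k,k'\in\{0,\dots,d\}$ *neighbors* if $|k-k'|=1$. Write $g_{k-1,k}=g_k$ and $g_{k,k-1}=-g_k$.

### 5.2 A system of slots

We first describe an abstract system, which Section 5.4 turns into a cake. There are $n$ *slots* in a row. A *placement* assigns real numbers $l_j,r_j$ to slot $j$, subject to
$$0\le l_1,\qquad r_j\le l_{j+1},\qquad r_n\le0. \tag{2}$$
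These numbers will be the displacements of the endpoints of the $j$th piece from their nominal positions. The *size* $s_j=r_j-l_j$ may be negative. By (2), $\sum_js_j\le0$.

**Slots.** For each $k\in\{0,\dots,d\}$ there is a *gauge* slot $Y_k$, and a *chamber* consisting of two slots $K_k,K'_k$. For each ordered pair $(k,k')$ of neighbors there are $d+2$ *wires* from $k$ to $k'$. Each wire has its own $dm$ encoder slots, one table slot, $q$ branch slots indexed by $b=0,\dots,q-1$, $dm$ decoder slots, and one output slot. Arrows indicate predecessors:
$$Y_k\to\text{encoder}\to\dots\to\text{encoder}\to\text{table}\to\{\text{branches}\}\to\text{decoder}\to\dots\to\text{decoder}\to\text{output}.$$

The order of slots in the row is different from their order along wires. First come all branch slots, then all gauges, all outputs and all table slots. These are followed by
$$K_0,K'_0,\ \text{train }1,\ K_1,K'_1,\ \dots,\ \text{train }d,\ K_d,K'_d .$$
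Each train consists of $m$ consecutive blocks. Each block contains one *pair* from every wire, namely a decoder immediately followed by an encoder.

This uses $\Theta(d^3)$ slots. Given a large $n$, take the largest even $d$ that fits. Reach exactly $n$ slots by adding copies of a branch slot to one wire.

**Tables.** Choose algebraically independent $\lambda_1,\dots,\lambda_d\in(1-\frac{\tau}{2n},1)$. The numbers
$$\Lambda_a=\prod_t\lambda_t^{a_t},\qquad a\in\{0,\dots,m\}^d,$$
are linearly independent over $\mathbb Q$. By Kronecker's theorem, the vectors $(\omega\Lambda_a)_a$ with $\omega\ge0$ are dense modulo 1.

Write $\langle z\rangle$ for the distance from $z$ to the nearest integer. By compactness there is $\Omega\ge1$, independent of $f$, such that for every ordered pair $(k,k')$ of neighbors some $\omega\in[0,\Omega]$ satisfies
$$|T(\Lambda_a)-g_{kk'}(a/m)|\le\tau\ \text{ for all }a,\qquad\text{where }T(s)=1-4\langle\omega s\rangle. \tag{3}$$
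The player who knows $g_{kk'}$ chooses this $\omega$ for all wires from $k$ to $k'$. Put
$$\delta=\frac{\tau}{8\Omega},\qquad\varepsilon=\frac\delta n,\qquad A=\frac n{\tau\varepsilon}.$$
The function $T$ is $4\Omega$-Lipschitz and bounded by 1 in absolute value. In particular, $s+\varepsilon T(s)$ is increasing.

Define $\psi_b$ from the function $z\mapsto\frac12-4\langle\omega z-b/q\rangle$ as follows. Round its values at multiples of $\delta$ to the nearest multiple of $\tau$, and interpolate linearly. This changes the function by at most $\tau$. Also $|\psi_b|\le2$, and $\psi_b$ is $12\Omega$-Lipschitz.

The sum $\langle\omega l-b/q\rangle+\langle\omega r-b/q\rangle$ is at least $\langle\omega(r-l)\rangle$ for every $b$. It exceeds this by at most $\tau$ when $b/q$ is nearest to $\omega l$ modulo 1. Hence
$$\Big|\max_b\big(\psi_b(l)+\psi_b(r)\big)-T(r-l)\Big|\le6\tau. \tag{4}$$
Thus $q$ additive agents can jointly evaluate a nonlinear function of a slot's size, wherever the slot is placed.

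**Agents.** The *level* of a chamber slot is $1+s/A$. The level of any other slot is its size $s$. Let $\kappa_\lambda(z)$ equal $z$ for $z\le0$ and $\lambda z$ for $z\ge0$.

Each slot has a distinct *owner*, who *sees* a few slots, including her own.

* The owner of a wire slot sees that slot and its immediate predecessors. She values her own slot at its size. She also values predecessors at their sizes, with three exceptions:
  * an encoder in train $t$ is worth $\kappa_{\lambda_t}(r)-\kappa_{\lambda_t}(l)$;
  * a decoder in train $t$ is worth $\kappa_{1/\lambda_t}(r)-\kappa_{1/\lambda_t}(l)$;
  * the table slot is worth $s+\varepsilon(\psi_b(l)+\psi_b(r))$ to the owner of branch $b$.
* Agent $\alpha_k$ owns $Y_k$. She sees $Y_k$ and $K'_k$, valued at their levels. She also sees the output of every wire into $k$, valued at $s-12\tau\varepsilon$.
* Agent $\beta_k$ owns $K_k$. She sees $K_k$ and $Y_k$, valued at their levels.
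* The *guard* $\gamma_k$ owns $K'_k$. She sees $K_k$ and $K'_k$, valued at $s+n-2$. Unlike the other agents, she also values each unseen slot, at $s-2$.

A *solution* is a placement together with a bijection specifying which agent *holds* each slot. Every non-guard must hold a slot of maximum value among those she sees. Every guard must hold a slot of maximum value among all slots, and this value must be nonnegative.

### 5.3 Every solution reveals a fixed point

**Proposition 3.** In any solution, let $h_t$ be the fraction of decoders in train $t$ that have $r>0$. Then $\|g(h)\|\le24\tau$.

Draw an arc from each slot to every slot its owner sees. This digraph is strongly connected. We use the following observation three times.

**Lemma 4.** Suppose each agent owns one slot, holds one slot and sees her own slot, and the digraph just described is strongly connected. Give the slots real numbers $w_j$, and let $\chi$ be nondecreasing. Suppose every agent who sees a slot $j$ holds a slot whose number is at least $\chi(w_j)$. Then the numbers, sorted in decreasing order, satisfy $w_{(t+1)}\ge\chi(w_{(t)})$.

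*Proof.* The top $t$ slots are seen by their $t$ owners and by at least one other agent. One of these agents holds a slot outside the top $t$. ∎

*Proof of Proposition 3.* Let $y_k$ be the size of $Y_k$, and let $x_k\ge y_k$ be the value obtained by $\alpha_k$. We abbreviate $g_{kk'}(h)$ to $g_{kk'}$.

**Step 1: all levels are near 1.** Let $Z$ be the largest distance of a level from 1. A non-guard's value for a slot she sees differs from its level by at most $\Delta=\frac\tau n(1+Z)+4\varepsilon$.

A guard holds a slot whose size is at least that of each slot she sees. If it is not a chamber slot, its size $s$ is at least 2, so $s\ge1+s/A$. In either case its level is at least that of each slot she sees.

By Lemma 4, all levels lie within $2n\Delta$ of each other. Some slot has size at most 0, and hence level at most 1. A slot held by a guard has level at least $1-n/A=1-\tau\varepsilon$. Therefore
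$$Z\le2n\Delta+\tau\varepsilon\le2\tau(1+Z)+2\tau,$$
which gives $Z<\frac12$.

So all non-chamber slots have sizes in $(\frac12,\frac32)$, and guards hold only chamber slots. Within each train, the intervals $[l,r]$ have positive length and disjoint interiors, and appear in increasing order.

**Step 2: a chamber of nonnegative size pushes a train to one side.** We show:

> **(P)** If both slots of chamber $k$ have size at least 0, then $g_{kk'}\ge\frac14$ for some neighbor $k'$.

If $k\ge1$ and $h_k=0$, take $k'=k-1$ and use (1). Otherwise $K_k$ has $l>0$, so $K'_k$ has $r>0$. Then $k<d$ by (2), and every slot of train $k+1$ has $l>0$. Thus $h_{k+1}=1$, and $k'=k+1$ works.

**Step 3: what a wire enforces.** Fix a wire from $k$ to $k'$. The next owner along the wire values each encoder or decoder at a positive multiple of its size. Let $E$ be the product of these multipliers over the encoders, and $D$ the product over the decoders.

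Let $a_t$ be the number of this wire's decoders in train $t$ that have $r>0$. The decoders with $r>0$ form a final segment of the train's decoders, so $\|a/m-h\|\le1/m$.

If the decoder of a pair in train $t$ has $r>0$, its multiplier lies in $[1,1/\lambda_t]$ and the encoder's is exactly $\lambda_t$. Otherwise the decoder's multiplier is 1 and the encoder's is at most 1. Hence
$$E\le\Lambda_a\le1,\qquad 1\le D\le1/\Lambda_a\le1+\tau. \tag{5}$$

Call the wire *clean* if none of its pairs has $l(\text{decoder})<0<r(\text{encoder})$. A clean wire has $E=\Lambda_a$ and $D=1/\Lambda_a$. Each train has at most one such pair, so at most $d$ wires are not clean.

Call the wire *reversed* if $\alpha_{k'}$ holds its output, and define
$$\Phi=D\big(Ey_k+\varepsilon T(Ey_k)\big).$$

Suppose the wire is not reversed. Its output can then be held only by its owner. Working backwards, every slot of the wire is held by its owner. Let $s$ be the size of the table slot. The owners' preferences give $s\ge Ey_k$. Together with (4), they show that the output has size at least $D(s+\varepsilon T(s)-6\tau\varepsilon)\ge\Phi-7\tau\varepsilon$.

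Suppose the wire is reversed. The output's owner must hold its predecessor, whose owner must hold a predecessor, and so on through one branch. In particular, the first encoder's owner holds $Y_k$. The inequalities along this path are reversed, so $s\le Ey_k$ and the output has size at most $\Phi+7\tau\varepsilon$.

Subtracting the $12\tau\varepsilon$ in the valuation of $\alpha_{k'}$ gives
$$x_{k'}\ge\Phi-19\tau\varepsilon\ \text{ if the wire is not reversed},\qquad x_{k'}\le\Phi-5\tau\varepsilon\ \text{ if it is}. \tag{6}$$

Only one agent holds $Y_k$, so at most one wire out of $k$ is reversed. Among the $d+2$ wires from $k$ to $k'$, one is therefore clean and not reversed.

**Step 4: the gauges are very close to 1.** Say that $\alpha_{k'}$ *takes* $Y_k$ if she holds the output of a wire from $k$. In all other cases, an agent $\alpha$, $\beta$ or $\gamma$ takes the slot she holds. By Step 3, taking is a bijection from these $3(d+1)$ agents to the gauges and chamber slots.

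By (5), $\Phi\le y_k+(1+\tau)\varepsilon$ for every wire, and $\Phi\ge y_k-(1+\tau)\varepsilon$ for a clean wire. So (6) gives $x_{k'}\ge y_k-2\varepsilon$ for all neighbors. It also gives $x_{k'}\le y_k+2\varepsilon$ when $\alpha_{k'}$ takes $Y_k$.

Apply Lemma 4 to this smaller system, with each $\alpha$ now seeing the neighboring gauges in place of the outputs. Each agent takes a slot whose level is at most $4\varepsilon$ below any level she sees. Some chamber slot has level at most 1, and some has level at least $1-\tau\varepsilon$. Hence
$$|y_k-1|\le(12d+9)\varepsilon\le n\varepsilon\quad\text{for all }k.$$

**Step 5: the wires read the correct table entries.** Suppose first that a wire has $E\ge\Lambda_a-6\varepsilon$, as every clean wire does. Then $|Ey_k-\Lambda_a|\le(n+6)\varepsilon\le2\delta$, so $|T(Ey_k)-T(\Lambda_a)|\le\tau$. By (3), (5) and the Lipschitz bound on $g$,
$$|D\,T(Ey_k)-g_{kk'}|\le4\tau .$$
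Thus $\Phi\le y_k+\varepsilon(g_{kk'}+4\tau)$. For a clean wire, also $\Phi\ge y_k+\varepsilon(g_{kk'}-4\tau)$.

If instead $E<\Lambda_a-6\varepsilon$, then $DE\le1-6\varepsilon$. Since $y_k>\frac12$, we get $\Phi\le y_k-3\varepsilon+2\varepsilon\le y_k+\varepsilon g_{kk'}$.

Now (6) gives, for all neighbors $k,k'$,
$$x_{k'}\ge y_k+\varepsilon(g_{kk'}-23\tau), \tag{7}$$
$$x_{k'}\le y_k+\varepsilon(g_{kk'}-\tau)\quad\text{if }\alpha_{k'}\text{ takes }Y_k. \tag{8}$$

In particular, $\alpha_k$ and $\alpha_{k'}$ cannot take each other's gauges. Adding the two instances of (8) would give $x_k+x_{k'}<y_k+y_{k'}$.

**Step 6: no $\alpha$ takes a neighboring gauge.** Let $\ell^*$ be the largest level of a chamber slot. Call a guard a *visitor* if she holds a slot outside her own chamber. By her valuation, that slot has size at least 2 and level $\ell^*$, and both slots of her own chamber have smaller levels.

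Call $k$ a *source* if $\beta_k$ takes $Y_k$ and $\alpha_k$ takes a neighboring gauge. We record three facts.

(a) *If $k$ is not a source, then $y_k\le\ell^*$.* Either $\beta_k$ holds $K_k$ or $\alpha_k$ holds $K'_k$, and that agent weakly prefers her slot to $Y_k$.

(b) *If $k$ is a source, then $y_k\ge\ell^*$ and (P) applies to $k$.* Both slots of chamber $k$ are held by guards, and at least one of these is a visitor. If the other is $\gamma_k$, her slot is at least as large as the visitor's. So both slots have level $\ell^*$ and size at least 2. Finally, $\beta_k$ weakly prefers $Y_k$ to $K_k$.

(c) *If $k$ is a source and $\alpha_k$ takes $Y_{k'}$, then $g_{kk'}<0$.* Here $k'$ is not a source, so $y_{k'}\le\ell^*\le y_k\le x_k$. By (8), $g_{k'k}\ge\tau$.

Suppose $k$ is a source. By (b), it has a neighbor $j$ with $g_{kj}\ge\frac14$. By (c), $\alpha_k$ does not take $Y_j$. By (7), $x_j>y_k\ge\ell^*$.

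So $\alpha_j$ does not take $K'_j$. She does not take $Y_j$, by (a). She does not take $Y_k$, which $\beta_k$ takes. She therefore takes $Y_{j'}$, where $j'$ is the other neighbor of $j$.

Now none of $\alpha_j,\alpha_k,\alpha_{j'}$ takes $Y_j$, so $\beta_j$ does, and $j$ is a source. But $g_{jj'}<0$ by (c), and $g_{jk}\le-\frac14$. This contradicts (P) for $j$. Hence there are no sources.

If some $\alpha_k$ takes $Y_{k+1}$, choose the least such $k$. Then no $\alpha$ takes $Y_k$, so $k$ is a source, a contradiction. Symmetrically, no $\alpha_k$ takes $Y_{k-1}$.

**Step 7: conclusion.** For each $k$, agents $\alpha_k$ and $\beta_k$ hold two of $Y_k,K_k,K'_k$, and a guard holds the third. If some guard were a visitor, her own chamber would host a visitor and so contain a slot of level $\ell^*$. This is impossible, so there are no visitors.

Thus $(\alpha_k,\beta_k,\gamma_k)$ hold either $(Y_k,K_k,K'_k)$ or $(K'_k,Y_k,K_k)$. In both cases their three preferences form a cycle of weak inequalities between the three levels. These levels are therefore equal, and $x_k=y_k$. The guard's value is nonnegative, so $y_k\ge1-\tau\varepsilon$.

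Choose $k$ to maximize $y_k$. If $y_k\ge1$, then (P) and (7) give a neighbor with a larger gauge, which is impossible. So every $y_k$ lies in $[1-\tau\varepsilon,1)$. Now (7) gives $g_{kk'}\le24\tau$ for all ordered pairs of neighbors. That is, $\|g(h)\|\le24\tau$. ∎

### 5.4 Realizing the system as a cake

**Bounding the placement.** Put $R=n^2(4An)^n$. Replace the functions $\kappa_\lambda(z)$ and $z/A$, which are applied to endpoints in the valuations above, by continuous functions that agree with them on $[-R,R]$ and have slope 1 outside. Every value in this modified system has the form $\mu s+e$, with $\mu\in[1/A,2]$ and $|e|\le n$.

In a solution of the modified system, Lemma 4 therefore applies to the sizes with $\chi(w)=4An\min\{w,-1\}$. A guard holds a slot of size at least $-n$, so all sizes are at least $-R/n$. By (2), all $l_j$ and $r_j$ lie in $[-R,R]$. Hence every solution of the modified system is a solution of the original one.

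**Valuing every slot.** In the modified system, each agent values slots at their size plus a constant, with at most one exceptional slot. Our ordering of the row ensures that she does not see either slot adjacent to the exceptional one. Guards have no exceptional slot. So agent $i$'s values can be written as
$$u_{ij}=s_j+p_{ij}(r_j)-p_{i,j-1}(l_j)+c_{ij}. \tag{9}$$
Here $|c_{ij}|\le n$, and $p_{ij}$ vanishes identically unless $j$ is a boundary of the exceptional slot. Each $p_{ij}$ is piecewise linear with $|p_{ij}|\le R$, and $z+p_{ij}(z)$ is strictly increasing. Also $p_{i0}(0)=p_{in}(0)=0$.

For a non-guard and a slot she does not see, define $u_{ij}$ by (9) with $c_{ij}=-7nR$.

Suppose every agent holds a slot maximizing $u_{ij}$ over all $j$. The total value of held slots is then at least the total value of owned slots. The sizes cancel in this comparison. The remaining part of each of the $2n$ values is at most $3R$ in absolute value, apart from the constants $-7nR$. So no non-guard holds a slot she does not see.

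**The cake.** Let $\bar c_i$ be the average of $c_{i1},\dots,c_{in}$. For a guard, $\bar c_i=0$. Put
$$P_{ij}(z)=p_{ij}(z)+\sum_{t\le j}(c_{it}-\bar c_i).$$
Let $B$ be a bound on all $|P_{ij}|$ that is independent of $f$. Choose $H\ge8nB$ such that $H/4$ is a multiple of $\delta$.

On the cake $[0,nH]$, define agent $i$'s cumulative value by
$$V_i(jH+z)=jH+z+P_{ij}(z)\qquad(0\le j\le n,\ |z|\le H/4),$$
and interpolate linearly in between. Then $V_i$ is piecewise linear and strictly increasing. It satisfies $V_i(0)=0$, $V_i(nH)=nH$ and $|V_i(x)-x|\le B$. Rescaling gives an instance on $[0,1]$.

Consider any proportional envy-free allocation. Each interval is worth at least $H$ to its holder, so it has length at least $H-2B$. The $j$th interval from the left is therefore $[(j-1)H+l_j,\ jH+r_j]$ with $|l_j|,|r_j|\le2nB\le H/4$. These numbers satisfy (2).

Agent $i$ values the $j$th interval at exactly $H+u_{ij}-\bar c_i$. Envy-freeness says that each agent holds a slot maximizing $u_{ij}$. Proportionality says that each guard's maximum is nonnegative. So the allocation is a solution of the slot system. By Proposition 3, its endpoints determine a point $h$ with $\|g(h)\|\le24\tau$.

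### 5.5 Simulating queries

Only the valuations of branch owners depend on $f$. For such an agent, let $V_i^0$ be the publicly known function obtained by replacing $\psi_b$ with zero. Its slope is at least $\frac12$.

The difference $V_i-V_i^0$ is at most $2\varepsilon\le\delta$ in absolute value. It is linear between public breakpoints that are at least $\delta$ apart. At each breakpoint it equals $\varepsilon\tau$ times an integer in $[-2q,2q]$, which one of the players knows.

An evaluation query is determined by two of these integers. The answer to a cut query with target $a$ lies within $2\delta$ of the public point $(V_i^0)^{-1}(a)$, so it is determined by $O(1)$ of them. Each query can therefore be answered exactly with $O(1)$ bits of communication.

*Proof of Theorem 3.* Given a protocol with $Q$ queries, Alice and Bob both run it on this cake with shared randomness, exchanging $O(Q)$ bits. With probability at least $2/3$, they obtain $h$ with $\|g(h)\|\le24\tau$, and hence an $\varepsilon_0$-approximate fixed point $c(h)$ of $f$. Theorem C gives $Q=2^{\Omega(d)}=2^{\Omega(n^{1/3})}$. ∎

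## 6. Remaining questions

The logarithm of the query complexity lies between $\Omega(n^{1/3})$ and $O(n\log n)$, and we do not determine it exactly. We also do not know whether polynomially many queries can guarantee value $c/n$ for a constant $c$ strictly between $\frac12$ and 1. Finally, Theorem 2 bounds queries only: it inherits the exponential amount of arithmetic used by Trim.

## References

* [ABKR19] E. R. Arunachaleswaran, S. Barman, R. Kumar, N. Rathi. Fair and efficient cake division with connected pieces. arXiv:1907.11019.
* [AM16] H. Aziz, S. Mackenzie. A discrete and bounded envy-free cake cutting protocol for any number of agents. FOCS 2016; arXiv:1604.03655.
* [Azi26] H. Aziz. A deterministic polynomial-query protocol for envy-free cake cutting. arXiv:2611.30002.
* [CDT09] X. Chen, X. Deng, S.-H. Teng. Settling the complexity of computing two-player Nash equilibria. *J. ACM* 56, 2009.
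* [FHLT26] A. Filos-Ratsikas, A. Hollender, M. Latifian, G. Tyrovolas. Envy-free cake-cutting for five agents. arXiv:2611.33149.
* [GKP19] A. Ganor, Karthik C. S., D. Pálvölgyi. On communication complexity of fixed point computation. arXiv:1909.10958.
* [HR23] A. Hollender, A. Rubinstein. Envy-free cake-cutting for four agents. FOCS 2023; arXiv:2311.02075.
* [KRS26] Y. Kawase, B. Roy, M. A. Sanpui. PPAD-completeness of contiguous envy-free cake cutting with additive valuations. arXiv:2610.19690.
* [MS26a] S. Mackenzie, M. Suzuki. Exact envy-free cake cutting with polynomial expected queries. arXiv:2610.28535.
* [MS26b] S. Mackenzie, M. Suzuki. Nearly settling the complexity of connected ε-envy-free cake cutting. arXiv:2611.20890.
* [SHA16] E. Segal-Halevi, A. Hassidim, Y. Aumann. Waste makes haste: bounded time algorithms for envy-free cake cutting with free disposal. *ACM Trans. Algorithms* 13, 2016; arXiv:1511.02599.
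* [Str80] W. Stromquist. How to cut a cake fairly. *Amer. Math. Monthly* 87, 1980.
* [Str08] W. Stromquist. Envy-free cake divisions cannot be found by finite protocols. *Electron. J. Combin.* 15, R11, 2008.
* [Su99] F. E. Su. Rental harmony: Sperner's lemma in fair division. *Amer. Math. Monthly* 106, 1999.
* [Woo80] D. R. Woodall. Dividing a cake fairly. *J. Math. Anal. Appl.* 78, 1980.
* [YB26] Q. Ye, Y. Bai. Cutting down the tower: single-exponential envy-free cake cutting. arXiv:2609.05191.
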